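\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,linkcolor=black,citecolor=black]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Sym}{\mathfrak{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\TT}{\mathsf{T}}
\newcommand{\QQ}{\mathsf{Q}}
\DeclareMathOperator{\Pois}{Pois}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Vol}{Vol}

\title{The Law of the Random Transposition Shuffle in the Full Range of Times}
\author{Claude}
\date{Autonomous unpublished manuscript}

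\begin{document}

\begin{abstract}
A run of the random transposition shuffle divides the deck into the connected components of the graph of swapped pairs. We prove an exact formula for the law of the shuffle on a component, valid for every size and at every time. The probability of a permutation is given by the volume of an explicit polytope, which has one inequality for each union of its cycles.

From this formula we identify the shuffle on the giant component in total variation distance, as soon as that component exists. It is a random permutation with explicit cycle weights, and it is asymptotically uniform after $\omega(n)$ steps. This strengthens Schramm's Poisson-Dirichlet theorem to total variation and extends it to the whole barely supercritical regime. We also obtain an explicit limit for the cycle lengths in the critical window, and sharp asymptotics for simple Hurwitz numbers of high genus with few parts. Finally, we show that the approximation of Jain-Sawhney, which Shen proved on the quotient space of repeated cards, holds on the full symmetric group precisely from $\frac n4(\log n+\log\log n)+\omega(n)$ steps onward.
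\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results}

Few Markov chains have been examined as closely as the random transposition shuffle. Diaconis-Shahshahani \cite{DS} showed that it mixes $n$ cards in $\frac12n\log n$ steps, and Teyssier \cite{T20} found the shape of the transition; see \cite{T26} for other conjugacy classes. Jain-Sawhney \cite{JS} explained this shape. Near the mixing time, the deck is close in total variation to a uniform permutation of all but a Poisson number of cards. A feature of the deck may, however, mix much earlier than the deck itself. This happens for decks with repeated cards, whose profile was found by Shen \cite{Sh1,Sh2}. No description of the shuffle on the full group was available at those earlier times, so \cite{Sh2} proves the approximation on the quotient space instead, using bounds for Kostka numbers.

A second line of work concerns times of order $n$. The shuffle has a phase transition after $n/2$ steps (Berestycki-Durrett \cite{BD}). Schramm \cite{Sch} proved that after $cn$ steps, with $c>1/2$, the largest cycles follow the Poisson-Dirichlet law, as they would for a uniform permutation of the giant component. Both lines lead to the same question: what is the law of the deck after a given number of shuffles? We answer it in this paper, first exactly and then asymptotically.

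\begin{defi}\label{def:shuffle}
Let $P_n$ be the measure on $\Sym_n$ that gives mass $2/n^2$ to each transposition and $1/n$ to the identity. Let $(\sigma_t)_{t\ge0}$ be the continuous-time shuffle, which starts at the identity and applies each transposition at rate $1/n$. Time $t$ corresponds to a Poisson number of steps of $P_n$, with mean $tn/2$. The \emph{graph} of a sequence of transpositions has an edge $\{i,j\}$ whenever $(i\,j)$ occurs in the sequence.

Given $N\ge1$ and $\beta>0$, apply each transposition of $\Sym_N$ at rate $1$ during time $\beta$. Let $g_N(\sigma)$ be the probability that the product is $\sigma$ and the graph is connected. Put $s=\beta N$, and let $\TT_{N,s}$ be the probability measure proportional to $g_N$.
\end{defi}

The graph of $\sigma_t$ is the Erd\H{o}s-R\'enyi graph $G(n,1-e^{-t/n})$. Given its components, the restrictions of $\sigma_t$ to them are independent, and a component of size $N$ carries the law $\TT_{N,tN/n}$. Thus the following theorem describes the whole deck. We write
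$$\psi_s(x):=\frac{1-e^{-sx}}{1-e^{-s}},\qquad 0\le x\le1.$$

\begin{thm}[Theorem \ref{thm:volume} in the text]\label{thm:exact}
Let $\sigma\in\Sym_N$ have cycle lengths $\mu_1,\ldots,\mu_\ell$, and let $(D_1,\ldots,D_\ell)$ be a Dirichlet vector with parameters $\mu_1,\ldots,\mu_\ell$. Then, for every $\beta>0$,
$$g_N(\sigma)=\frac{(1-e^{-s})^{N-1}}{N!}\,W(\sigma),\qquad W(\sigma):=\PP\left(\sum_{i\in A}D_i\le\psi_s\Big(\sum_{i\in A}\frac{\mu_i}N\Big)\text{ for all }A\subset[\ell]\right).$$
\end{thm}

The point is that $W(\sigma)$ is a probability. The classical character formula for the shuffle is an alternating sum with very large cancellations at early times, whereas here nothing cancels. For instance, one sees at once that $g_N$ increases when two cycles are merged, and that it is largest on $N$-cycles.

Let $H_K(\sigma)$ be the number of $K$-tuples of transpositions that have product $\sigma$ and a connected graph. Up to normalization, these are the simple Hurwitz numbers, and
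\begin{equation}\label{eq:egf}
e^{\beta\binom N2}g_N(\sigma)=\sum_K H_K(\sigma)\frac{\beta^K}{K!}.
\end{equation}
Theorem \ref{thm:exact} is therefore also a closed formula for their generating series in all genera. The case $\ell=1$ is due to Jackson \cite{Jac}; see also Alon-Kozma \cite{AK}. The leading term as $\beta\to0$ is Hurwitz's genus zero formula \cite{Hur}. General formulas are known in terms of Hodge integrals \cite{ELSV} and of free fermions \cite{Ok}, but we have not found the volume formula in the literature.

To describe the giant component, we need a measure with cycle weights in the sense of \cite{BUV}.

\begin{defi}\label{def:Q}
For $s>0$, let
$$a=\psi_s'(0)=\frac s{1-e^{-s}},\qquad b=\psi_s'(1)=\frac s{e^s-1},\qquad w_j=w_j(s):=\PP(b\le\bar\Gamma_j\le a),$$
where $\bar\Gamma_j$ is the average of $j$ independent standard exponential variables. Let $\QQ_{N,s}$ be the measure on $\Sym_N$ under which a permutation has probability proportional to $\prod_iw_{\mu_i}$.
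\end{defi}

\begin{thm}[Theorem \ref{thm:comp} in the text]\label{thm:giant}
Suppose $(t-1)n^{1/3}\to+\infty$. Condition on the components of the graph of $\sigma_t$, let $N$ be the size of the largest one, and put $s=tN/n$. Let $\mathcal L$ be the conditional law of the restriction of $\sigma_t$ to that component. Then
$$d_{TV}(\mathcal L,\QQ_{N,s})\to0\quad\text{in probability},$$
and the cycle lengths of this restriction, divided by $N$, converge to the Poisson-Dirichlet law $\mathrm{PD}(1)$. Moreover, in probability,
$$d_{TV}(\mathcal L,U_{\Sym_N})\longrightarrow\begin{cases}0&t\to\infty,\\ d_{TV}\Big(\bigotimes_{j\ge1}\Pois\big(w_j(t\theta)/j\big),\bigotimes_{j\ge1}\Pois(1/j)\Big)&t>1\text{ fixed},\end{cases}$$
where $\theta>0$ solves $\theta=1-e^{-t\theta}$.
\end{thm}

Schramm's theorem is the Poisson-Dirichlet assertion for fixed $t>1$. His coupling was developed further by Berestycki-Schramm-Zeitouni \cite{BSZ} to obtain mixing at times of order $n\log n$. Berestycki-Kozma \cite{BK} computed the expected number of cycles of each length at every time. Theorem \ref{thm:giant} controls every event, and its hypothesis is exactly the condition under which a giant component exists.

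Inside the critical window, the formula again has an explicit limit.

\begin{defi}\label{def:S}
For $x=(x_1,\ldots,x_\ell)$ with positive entries summing to $1$, let $\zeta_1,\ldots,\zeta_\ell$ be the increments of a standard Brownian bridge over consecutive intervals of lengths $x_1,\ldots,x_\ell$. For $\kappa>0$, put
$$\Phi_\kappa(x):=\PP\Big(\zeta(A)\le\tfrac{\sqrt\kappa}2\,x(A)\big(1-x(A)\big)\text{ for all }A\subset[\ell]\Big),$$
where $x(A)=\sum_{i\in A}x_i$, and likewise for $\zeta$. Let $\mathsf S_\kappa$ be the law on finite sequences $x$, of any length $\ell\ge1$, with density proportional to $\Phi_\kappa(x)/(\ell!\,x_1\cdots x_\ell)$ with respect to $dx_1\cdots dx_{\ell-1}$.
\end{defi}

\begin{thm}[Theorem \ref{thm:critcomp} in the text]\label{thm:crit}
Let $t=1+\lambda n^{-1/3}$ with $\lambda\in\R$ fixed. Let $\gamma_1>\gamma_2>\cdots$ be the excursion lengths of $B_u+\lambda u-u^2/2$ above its running minimum, where $B$ is a Brownian motion. Split each $\gamma_i$ independently, in proportions drawn from $\mathsf S_{\gamma_i^3}$. Then the ordered cycle lengths of $\sigma_t$, divided by $n^{2/3}$, converge in distribution in $\ell^2$ to the ordered pieces.
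\end{thm}

The $\gamma_i$ are the limiting component sizes found by Aldous \cite{Al}, and the number of splits in this window was studied in \cite{BD}. We recall that D.~Yeo has announced work on this window by probabilistic methods. We have not seen the details, and what we claim here is the explicit form of the limit.

We now turn to a fixed number of steps, where the sign of the permutation is prescribed.

\begin{thm}[Theorem \ref{thm:fixed} in the text]\label{thm:discrete}
Fix $\varepsilon,\Lambda>0$. Let $N\to\infty$ and $K\ge(1+\varepsilon)N$, and define $s$ by $\frac s2\coth\frac s2=\frac K{N-1}$. Uniformly over $\sigma\in\Sym_N$ with sign $(-1)^K$ and $\sum_i\mu_i^{-1/2}\le\Lambda$,
\begin{equation}\label{eq:hurwitz}
H_K(\sigma)=(1+o(1))\,\frac{2\,K!}{N!}\Big(\frac Ns\Big)^K\frac{(2\sinh\frac s2)^{N-1}}{\sqrt{2\pi(K-Nab)}}\prod_iw_{\mu_i}(s).
\end{equation}
The product of a uniform $K$-tuple of transpositions with connected graph is within $o(1)$, in total variation, of $\QQ_{N,s}$ conditioned on the sign $(-1)^K$. In particular, this describes $P_n^{*k}$ on its giant component for all $k\ge(\frac12+\varepsilon)n$, where $K$ is the number of transpositions falling in that component.
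\end{thm}

Here the genus is at least proportional to the degree $N$. In that regime, Chapuy-Louf-Walsh \cite{CLW} estimated the unconnected numbers for $\sigma=\mathrm{id}$. Formula \eqref{eq:hurwitz} is an asymptotic equivalent for the connected numbers, and it covers all but an arbitrarily small fraction of the permutations of the right sign.

Our last result returns to the approximation used in \cite{JS,Sh2}. Let $\nu_n^k$ be the measure obtained by fixing a uniformly chosen set of $\Pois(ne^{-2k/n})$ cards, conditioned to be at most $n$, and permuting the other cards uniformly.

\begin{cor}\label{cor:JS}
Suppose $k/n\to\infty$. Then $d_{TV}(P_n^{*k},\nu_n^k)\to0$ if and only if
$$k=\frac n4(\log n+\log\log n)+\omega(n).$$
\end{cor}

So the approximation holds on the full group for about half of the time before the deck is mixed, and hence simultaneously for every statistic and every quotient $H\backslash\Sym_n$. For decks with $l$ copies of each card, this includes the cutoff window of \cite{Sh2} whenever $l=o(n/\log n)$. At earlier times, Theorem \ref{thm:discrete} gives the correct replacement for $\nu_n^k$. Unlike \cite{JS,Sh2}, we do not give a rate of convergence in the corollary.

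We now describe the proof. The starting point is the standard determinantal form of the character expansion, which underlies the Toda equations of Okounkov \cite{Ok}. We take the ratio of two such determinants and expand it as a sum over paths. The main observation is that the weight of these paths is a volume, and that their signs perform an exact inclusion-exclusion for a polymatroid. Cutting the polymatroid into cones then isolates the connected part.

For the asymptotic results, we attach an independent exponential variable to each card. Then $\TT_{N,s}$ and $\QQ_{N,s}$ become the laws of a uniform permutation conditioned on two events, and we show that these events nearly coincide. After summing over $\sigma$, Theorem \ref{thm:exact} reduces to the known description of connectivity by breadth-first search \cite{Sp,HS}. Our estimates at the two ends of $\psi_s$ are in the spirit of van der Hofstad-Spencer \cite{HS}.

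\subsection{What remains open?}

Our proof uses the fact that the eigenvalues for transpositions are sums of contents. It would be interesting to find a volume formula for $k$-cycles, or for the transposition walk on perfect matchings. A bijective proof of Theorem \ref{thm:exact} might show how to do this.

Two regimes are left open for transpositions. First, we treat the critical and barely supercritical regimes only in continuous time. Second, \eqref{eq:hurwitz} does not cover permutations with a linear number of cycles. For $\sigma=\mathrm{id}$, Theorem \ref{thm:volume} identifies $Ng_N(\sigma)$ with the volume of the permutohedron of a geometric progression (see \cite{Po} for such volumes). Sharp asymptotics for that volume should lead to the classical Hurwitz numbers in high genus.

\subsection{Notation}

We write $[N]=\{1,\ldots,N\}$ and $y(A)=\sum_{i\in A}y_i$. A set is \emph{invariant} for $\sigma$ if it is a union of cycles of $\sigma$, and $\sigma|_A$ is the restriction to such a set. A \emph{chain} of $\sigma\in\Sym_N$ is a family $A_1\subsetneq\cdots\subsetneq A_r$ of invariant sets other than $\emptyset$ and $[N]$, where $r=0$ is allowed. The uniform measure on $\Sym_N$ is $U_{\Sym_N}$, and $\omega(n)$ denotes a quantity whose ratio to $n$ tends to $+\infty$. The letters $c,C$ denote positive constants that may change from line to line, and $f\asymp g$ means $cg\le f\le Cg$. We set $1/j!=0$ for $j<0$. Standard facts about the components of random graphs are taken from \cite[Chapters 3 and 5]{JLR}.

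\subsection{Outline of the paper}

Section \ref{sec:volume} proves the exact formula. Section \ref{sec:tv} deduces Theorem \ref{thm:giant}, and Section \ref{sec:crit} deduces Theorem \ref{thm:crit}. Section \ref{sec:fixed} passes to a fixed number of steps and proves Theorem \ref{thm:discrete} and Corollary \ref{cor:JS}.

\section{Expressing the shuffle as a volume}\label{sec:volume}

Throughout this section, $\beta>0$ is fixed, $q=e^{-\beta}$ and $F(j)=1-q^j$. For $\sigma\in\Sym_N$, define the polytope
$$\mathcal K_\sigma:=\{y\in\R_{\ge0}^N:\ y(A)\le F(|A|)\text{ for every invariant set }A\}.$$
Let $V(\sigma)$ be its volume. Let $V^\circ(\sigma)$ be the volume of its face $\{y([N])=F(N)\}$, measured by $dy_1\cdots dy_{N-1}$. By convention, $V=1$ when $N=0$ and $V^\circ=1$ when $N=1$. We prove the following form of Theorem \ref{thm:exact}.

\begin{thm}\label{thm:volume}
For every $N\ge1$ and $\sigma\in\Sym_N$, we have $g_N(\sigma)=V^\circ(\sigma)/N$.
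\end{thm}

The two statements are equivalent. Indeed, the simplex $\{y\ge0:y([N])=F(N)\}$ has volume $F(N)^{N-1}/(N-1)!$. The sums of a uniform point of this simplex over the cycles, divided by $F(N)$, form a Dirichlet vector with parameters $\mu_i$. Finally, $F(j)/F(N)=\psi_s(j/N)$.

\subsection{Generating series and related notations}

We work with formal power series in $p_1,p_2,\ldots$, where $p_j$ has degree $j$, and we write $p_\sigma=\prod_ip_{\mu_i}$. For a family $f$ of class functions on the groups $\Sym_N$, put
$$\langle f\rangle:=\sum_{N\ge0}\frac{q^{-\binom N2}}{N!}\sum_{\sigma\in\Sym_N}f(\sigma)p_\sigma.$$
This series determines $f$. We have $\langle f\rangle\langle f'\rangle=\langle f*f'\rangle$, where
\begin{equation}\label{eq:conv}
(f*f')(\sigma)=\sum_{A\text{ invariant}}q^{|A|(N-|A|)}f(\sigma|_A)f'(\sigma|_{[N]\setminus A}).
\end{equation}

Let $P(\sigma)$ be the probability that the product in Definition \ref{def:shuffle} equals $\sigma$, with no condition on the graph, and let $\tau(p):=\langle P\rangle$. Two disjoint sets $A,A'$ are joined by no transposition with probability $q^{|A||A'|}$. Decomposing the graph into components therefore gives
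\begin{equation}\label{eq:exp}
\tau(p)=\exp\langle g\rangle,\qquad\text{where }g_0:=0.
\end{equation}

We recall some facts from \cite[Chapter I]{Mac}. Let $d_\lambda$ be the dimension of the irreducible representation $\lambda$, and let $c(\lambda)$ be the sum of the contents of its boxes. The sum of all transpositions acts on this representation as the scalar $c(\lambda)$. Fourier inversion and the Frobenius formula give
\begin{equation}\label{eq:frob}
\tau(p)=\sum_\lambda\frac{d_\lambda}{|\lambda|!}\,q^{-c(\lambda)}s_\lambda(p),
\end{equation}
where $s_\lambda$ is the Schur function. Put $h_j=\frac1{j!}\sum_{\sigma\in\Sym_j}p_\sigma$, with $h_j=0$ for $j<0$. If $\lambda$ has at most $M$ rows, then, with determinants of size $M$,
\begin{equation}\label{eq:JT}
s_\lambda=\det[h_{\lambda_i-i+v}],\qquad\frac{d_\lambda}{|\lambda|!}=\det\Big[\frac1{(\lambda_i-i+u)!}\Big],\qquad c(\lambda)=\sum_{i=1}^M\big(e(\lambda_i-i)-e(-i)\big),
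\end{equation}
where $e(k)=k(k+1)/2$. Finally, $\tau(qp)$ denotes the series obtained from $\tau$ by replacing each $p_j$ by $q^jp_j$.

\subsection{Inclusion-exclusion for the polytope}

\begin{lemma}\label{lem:chains}
Let $\sigma\in\Sym_N$, and let $y\in\R^N_{\ge0}$ satisfy $y([N])\le F(N)$. Then
$$\one\{y\in\mathcal K_\sigma\}=\sum_{A_1\subsetneq\cdots\subsetneq A_r}(-1)^r\prod_{i=1}^r\one\{y(A_i)>F(|A_i|)\},$$
where the sum runs over the chains of $\sigma$.
\end{lemma}

\begin{proof}
Put $\phi(A)=y(A)-F(|A|)$, and call an invariant set \emph{overfull} if $\phi(A)>0$. Neither $\emptyset$ nor $[N]$ is overfull. If no set is overfull, then both sides equal $1$.

Otherwise, let $A^*$ maximize $\phi$ among invariant sets. Since $F$ is concave, $\phi$ is supermodular. Hence, for every overfull $A$,
$$\phi(A\cap A^*)\ge\phi(A)+\phi(A^*)-\phi(A\cup A^*)\ge\phi(A)>0,$$
so $A\cap A^*$ is overfull. Let $m(A)$ be the sum of $(-1)^r$ over the chains of overfull sets whose largest element is $A$. Removing the largest element shows that
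\begin{equation}\label{eq:mobius}
1+\sum_{B\subset A}m(B)=0\qquad\text{for every overfull }A,
\end{equation}
where $B$ ranges over overfull sets, including $A$.

We claim that $m(A)=0$ whenever $A\not\subset A^*$. By induction on $|A|$, the left side of \eqref{eq:mobius} equals $m(A)+1+\sum_{B\subset A\cap A^*}m(B)$. By \eqref{eq:mobius} for $A\cap A^*$, this equals $m(A)$, which proves the claim. The sum in the lemma is thus $1+\sum_{B\subset A^*}m(B)=0$.
\end{proof}

\begin{lemma}\label{lem:cones}
For $N\ge1$ and $\sigma\in\Sym_N$,
$$N\,V(\sigma)=\sum_{\emptyset\ne A\text{ invariant}}q^{|A|(N-|A|)}\,F(|A|)\,V^\circ(\sigma|_A)\,V(\sigma|_{[N]\setminus A}).$$
\end{lemma}

\begin{proof}
Consider the face of $\mathcal K_\sigma$ on which $y(A)=F(|A|)$. A point of this face satisfies
$$y(B)\le F(|B|)\quad(B\subset A),\qquad y(B')\le F(|A|+|B'|)-F(|A|)=q^{|A|}F(|B'|)\quad(B'\cap A=\emptyset)$$
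for invariant $B,B'$. Conversely, these inequalities imply
$$y(B\cup B')\le F(|B|)+q^{|B|}F(|B'|)=F(|B\cup B'|).$$
So the face is the product of the face defining $V^\circ(\sigma|_A)$ and the dilate of $\mathcal K_{\sigma|_{[N]\setminus A}}$ by the factor $q^{|A|}$. Its Euclidean $(N-1)$-volume is therefore
$$\sqrt{|A|}\;V^\circ(\sigma|_A)\,q^{|A|(N-|A|)}\,V(\sigma|_{[N]\setminus A}),$$
and its hyperplane is at distance $F(|A|)/\sqrt{|A|}$ from the origin. Now cut $\mathcal K_\sigma$ into cones with apex at the origin, one over each facet. The facets $y_i=0$ contribute nothing, and the others give the formula.
\end{proof}

\subsection{A ratio of determinants}

\begin{prop}\label{prop:ratio}
We have $\tau(p)/\tau(qp)=\langle V\rangle$.
\end{prop}

\begin{proof}
Fix $N\ge1$ and put $M=N+1$. We compare the terms of degree $N$, and we ignore all terms of higher degree.

\smallskip\noindent\emph{Step 1: two determinants.} For $1\le u,v\le M$, let
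$$E_{uv}:=\sum_{k\ge-M}\frac{q^{-e(k)+e(-v)}}{(k+u)!}\,h_{k+v}=\sum_{j\ge0}\frac{q^{jv-e(j)}}{(j+u-v)!}\,h_j.$$
Apply the Cauchy-Binet formula, writing a decreasing sequence of $M$ indices as $k_i=\lambda_i-i$. By \eqref{eq:frob} and \eqref{eq:JT}, we get $\det E=\tau(p)$.

Let $E'$ be the submatrix with $u,v\ge2$. The same argument applies with $k_i=\lambda_i-i-1$ for $1\le i\le M-1$. It replaces $c(\lambda)$ by $c(\lambda)-|\lambda|$, so $\det E'=\tau(qp)$.

\smallskip\noindent\emph{Step 2: column operations.} Replace column $v$ of $E$ by $\sum_{v'=v}^M\frac{(-1)^{v'-v}}{(v'-v)!}\,(\text{column }v')$. This changes neither determinant. The degree $j$ part of the new entry $(u,v)$ vanishes if $v>u+j$. If $u+j\le M$, the binomial theorem shows that it equals
\begin{equation}\label{eq:entry}
q^{jv-e(j)}\,\frac{(1-q^j)^{j+u-v}}{(j+u-v)!}\,h_j.
\end{equation}
For $j=0$ this is $\one\{u=v\}$. So the new matrix is $I+X$, where $X$ has no constant term. The Schur complement formula gives
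\begin{equation}\label{eq:schur}
\frac{\tau(p)}{\tau(qp)}=1+\sum_{r\ge1}(-1)^{r-1}\sum_{\substack{u_0=u_r=1\\u_1,\ldots,u_{r-1}\ge2}}X_{u_0u_1}\cdots X_{u_{r-1}u_r}.
\end{equation}

\smallskip\noindent\emph{Step 3: the weight of a path.} Take the part of degree $j_i\ge1$ in the $i$-th factor. Put $J_i=j_1+\cdots+j_i$, with $J_0=0$ and $J_r=N$. In a nonzero term we have $u_i\le u_{i-1}+j_i\le1+J_i\le M$, so \eqref{eq:entry} applies to every factor. Set $n_i=j_i+u_{i-1}-u_i\ge0$. Then $u_i=1+J_i-(n_1+\cdots+n_i)$, and the conditions on the path become
\begin{equation}\label{eq:path}
n_1+\cdots+n_i<J_i\quad(1\le i<r),\qquad n_1+\cdots+n_r=N.
\end{equation}
Using $\sum_ij_iJ_i=\frac12(N^2+\sum_ij_i^2)$, we compute
$$\sum_i\big(j_iu_i-e(j_i)\big)=\frac{N^2+N}2-\sum_in_i(N-J_{i-1})=-\binom N2+\sum_in_iJ_{i-1}.$$
Since $q^{J_{i-1}}(1-q^{j_i})=F(J_i)-F(J_{i-1})$, the weight of the path is
$$q^{-\binom N2}\prod_ih_{j_i}\cdot\prod_i\frac{\big(F(J_i)-F(J_{i-1})\big)^{n_i}}{n_i!}.$$
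The last product is the volume of the set of $0\le x_1\le\cdots\le x_N\le F(N)$ that have exactly $n_i$ coordinates in $(F(J_{i-1}),F(J_i)]$ for each $i$. The inequalities in \eqref{eq:path} say that $x_{J_i}>F(J_i)$ for $i<r$. Substitute $x_k=y_1+\cdots+y_k$ and sum over the $n_i$. The degree $N$ part of \eqref{eq:schur} becomes
$$q^{-\binom N2}\sum_{r\ge1}(-1)^{r-1}\sum_{j_1+\cdots+j_r=N}\ \prod_ih_{j_i}\cdot\Vol\{y\ge0:\ y([N])\le F(N),\ y([J_i])>F(J_i)\text{ for }i<r\}.$$

\smallskip\noindent\emph{Step 4: summing over chains.} By the definition of $h_j$,
$$\prod_ih_{j_i}=\frac1{N!}\sum_{\substack{A_1\subset\cdots\subset A_{r-1}\subset[N]\\|A_i|=J_i}}\ \sum_{\substack{\sigma\in\Sym_N\\\text{every }A_i\text{ invariant}}}p_\sigma.$$
The volume above is unchanged when each $[J_i]$ is replaced by $A_i$. Exchanging the sums and applying Lemma \ref{lem:chains}, we find that the degree $N$ part is $\frac{q^{-\binom N2}}{N!}\sum_\sigma V(\sigma)p_\sigma$.
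\end{proof}

\subsection{Proof of Theorem \ref{thm:volume}}

\begin{proof}[Proof of Theorem \ref{thm:volume}]
By \eqref{eq:exp} and Proposition \ref{prop:ratio},
$$\log\langle V\rangle=\langle F(N)\,g_N\rangle.$$
Let $\mathsf D$ be the derivation that multiplies the degree $N$ part of a series by $N$. By \eqref{eq:conv}, Lemma \ref{lem:cones} says that $\mathsf D\langle V\rangle=\langle F(N)V^\circ\rangle\,\langle V\rangle$. Hence
$$\langle F(N)V^\circ\rangle=\mathsf D\log\langle V\rangle=\langle NF(N)\,g_N\rangle.$$
Comparing coefficients gives $V^\circ=Ng_N$.
\end{proof}

\begin{rmk}
For example, if $\sigma$ is the identity of $\Sym_3$, the face is a hexagon of area $\frac12(1-q)^4(1+4q+q^2)$. One third of this agrees with the value of $g_3(\sigma)$ computed from the character table.

The theorem can also be read through the correspondence between cycles and faces of concave majorants \cite{Spi,AP}. Let $0=U_0<U_1<\cdots<U_{N-1}<U_N=1$ be uniform order statistics, conditioned on $U_j\le\psi_s(j/N)$ for all $j$. Then the cycle lengths under $\TT_{N,s}$ are distributed as the lengths of the faces of the concave majorant of $j\mapsto U_j$. We shall not need this description.
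\end{rmk}

\section{From the volume formula to total variation distance}\label{sec:tv}

This section proves the following statement about a single component.

\begin{thm}\label{thm:comp}
There is an absolute constant $C$ such that, for all $N\ge1$ and $s\ge1$,
\begin{equation}\label{eq:large}
d_{TV}(\TT_{N,s},U_{\Sym_N})+d_{TV}(\QQ_{N,s},U_{\Sym_N})\le Cse^{-s/2}.
\end{equation}
Now let $N\to\infty$, and let $s$ depend on $N$ with $s^2N\to\infty$. Then the following hold.
\begin{enumerate}
\item $d_{TV}(\TT_{N,s},\QQ_{N,s})\to0$.
\item Under $\TT_{N,s}$, the ordered cycle lengths divided by $N$ converge to $\mathrm{PD}(1)$.
\item If $s\to s_\infty\in(0,\infty)$, then $d_{TV}(\TT_{N,s},U_{\Sym_N})$ converges to the total variation distance between $\bigotimes_j\Pois(w_j(s_\infty)/j)$ and $\bigotimes_j\Pois(1/j)$.
\end{enumerate}
\end{thm}

This implies Theorem \ref{thm:giant}. When $(t-1)n^{1/3}\to\infty$, the largest component has size $N\ge c\min(t-1,1)n$ with high probability. Hence $s^2N\ge N^3/n^2\to\infty$ in probability. Also, $s\to\infty$ when $t\to\infty$, and $N/n\to\theta$ when $t>1$ is fixed.

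\subsection{Two conditionings of a uniform permutation}

Let $\sigma$ be uniform in $\Sym_N$. Let $y_1,\ldots,y_N$ be independent standard exponential variables, independent of $\sigma$, and put $Y=y([N])$. The \emph{slope} of a cycle $\mathcal C$ of $\sigma$ is $y(\mathcal C)/|\mathcal C|$. Given $\sigma$, the slopes are independent, and a cycle of length $j$ has slope distributed as $\bar\Gamma_j$. For an interval $I$, define the events
$$\cA:=\{y(A)\le Y\psi_s(|A|/N)\text{ for every invariant }A\},\qquad\cB(I):=\{\text{all slopes lie in }I\},$$
and put $\cB=\cB([b,a])$. Then
$$\PP(\cA\mid\sigma)=W(\sigma),\qquad\PP(\cB\mid\sigma)=\prod_iw_{\mu_i}.$$
By Theorem \ref{thm:exact}, the measures $\TT_{N,s}$ and $\QQ_{N,s}$ are the laws of $\sigma$ given $\cA$ and given $\cB$. In particular,
\begin{equation}\label{eq:symdiff}
d_{TV}(\TT_{N,s},\QQ_{N,s})\le\PP(\cA\triangle\cB)/\PP(\cB).
\end{equation}
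The event $\cA$ depends only on $\sigma$ and $y/Y$, so it is independent of $Y$, also conditionally on $\sigma$.

We note that $b<1<a$, $a-b=s$ and $ae^{-a}=be^{-b}$. The Chernoff bound gives
\begin{equation}\label{eq:wtail}
1-w_j\le2(ae^{1-a})^j.
\end{equation}
Since $\psi_s$ is concave, applying the definition of $\cA$ to a cycle and to its complement shows that
\begin{equation}\label{eq:slopes}
\text{on $\cA$, every slope lies in }[bY/N,\ aY/N].
\end{equation}

\begin{lemma}\label{lem:beta}
There is a positive nondecreasing function $\alpha(s)$, with $e^{-\alpha(s)}\le ae^{1-s/2}$, such that for $1\le j<N$,
$$\PP\big(y([j])>Y\psi_s(j/N)\big)\le e^{-\alpha(s)\min(j,N-j)}.$$
\end{lemma}

\begin{proof}
Write $x=j/N$ and $\psi=\psi_s(x)>x$. The event is $(1-\psi)y([j])-\psi\,y([N]\setminus[j])>0$. By the Chernoff bound, its probability is at most $e^{-Nk_s(x)}$, where
$$e^{-k_s(x)}=\Big(\frac\psi x\Big)^x\Big(\frac{1-\psi}{1-x}\Big)^{1-x}.$$
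Let $\alpha(s)=\inf_{0<x<1}k_s(x)/\min(x,1-x)$. This ratio is continuous and positive, and it tends to $a-1-\log a>0$ and $b-1-\log b>0$ at the two ends. So $\alpha(s)>0$. It is nondecreasing because $\psi_s(x)$ increases with $s$.

For $x\le\frac12$, use $\psi\le ax$, $1-\psi\le e^{-sx}$ and $(1-x)^{-(1-x)}\le e^x$. For $x\ge\frac12$, use $\psi\le1$, $x^{-x}\le e^{1-x}$ and $1-\psi=e^{-sx}\psi_s(1-x)\le ae^{-s/2}(1-x)$. In both cases, $e^{-k_s(x)}\le(ae^{1-s/2})^{\min(x,1-x)}$.
\end{proof}

\subsection{Estimates for bounded $s$}

In this subsection, $s\le s_0$, and constants may depend on $s_0$. Let $\delta>0$ be smaller than a suitable constant. Put
$$I_\pm=[b\mp\delta s,\ a\pm\delta s],\qquad\cB_\pm=\cB(I_\pm),$$
so that $\cB_-\subset\cB\subset\cB_+$. Let $L$ be the total length of the cycles whose slope differs from $1$ by more than $\delta^2s$.

\begin{lemma}\label{lem:sandwich}
We have
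$$\cA\cap\{|Y/N-1|\le\delta s/a\}\subset\cB_+,\qquad\cB_-\cap\{L\le\delta^2N\}\subset\cA.$$
\end{lemma}

\begin{proof}
The first inclusion follows from \eqref{eq:slopes}. For the second, note that $-\psi_s''\asymp s$ on $[0,1]$. Hence
$$\psi_s(x)\ge x+csx(1-x),\qquad\psi_s(x)\ge ax-Csx^2,\qquad1-\psi_s(1-x)\le bx+Csx^2.$$
Work on $\cB_-\cap\{L\le\delta^2N\}$. All slopes are within $s$ of $1$, so every invariant set satisfies
\begin{equation}\label{eq:dev}
\big|y(A)-|A|\big|\le2\delta^2sN.
\end{equation}
In particular, $|Y/N-1|\le2\delta^2s$. Let $A$ be invariant, put $x=|A|/N$, and let $c_1$ be a small constant. If $x\le c_1\delta$, then
$$y(A)\le(a-\delta s)|A|\le(1-2\delta^2s)(a-\delta s/2)|A|\le Y\psi_s(x).$$
If $1-x\le c_1\delta$, then
$$Y-y(A)\ge(b+\delta s)(N-|A|)\ge(1+2\delta^2s)(b+\delta s/2)(N-|A|)\ge Y(1-\psi_s(x)).$$
In the remaining case, $Y\psi_s(x)\ge|A|+c\delta sN-2\delta^2sN\ge y(A)$, by \eqref{eq:dev}.
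\end{proof}

For $I_-\subset I\subset I_+$, put $w_j^I=\PP(\bar\Gamma_j\in I)$. By Stirling's formula, the density of $\bar\Gamma_j$ at $u$ is at most
\begin{equation}\label{eq:density}
u^{-1}\sqrt j\,e^{-j(u-1-\log u)}.
\end{equation}
Since $a-1\asymp s\asymp1-b$, this and the Chernoff bound give
\begin{equation}\label{eq:gamma}
\begin{gathered}
w_j^I\le Cs\sqrt j,\qquad1-w_j^I\le2e^{-cs^2j},\qquad w_j^{I_+}-w_j^{I_-}\le C\delta s\sqrt j\,e^{-cs^2j},\\
\PP(|\bar\Gamma_j-1|>\delta^2s)\le2e^{-c\delta^4s^2j}.
\end{gathered}
\end{equation}
Let $z_k=z_k^I$ be the probability of $\cB(I)$ for a deck of $k$ cards, with $z_0=1$, and put $Z_k=z_0+\cdots+z_k$.

\begin{lemma}\label{lem:z}
Uniformly over $I_-\subset I\subset I_+$ and $k\ge1$, we have $Z_k\asymp1+s^2k$ and $z_k=z_\infty+O(1/k)$, for a number $z_\infty\asymp s^2$.
\end{lemma}

\begin{proof}
The cycle index formula gives $\sum_kz_ku^k=\exp\sum_jw^I_ju^j/j$, and hence $kz_k=\sum_{j=1}^kw^I_jz_{k-j}$. By \eqref{eq:gamma},
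$$\sum_{j\le k}w^I_j/j=\log(1+s^2k)+O(1).$$
Let $\Pi_j\sim\Pois(w_j^I/j)$ be independent. Then
$$\exp\Big(\sum_{j\le k/2}\frac{w_j^I}j\Big)\,\PP\Big(\sum_{j\le k/2}j\Pi_j\le k\Big)\le Z_k\le\exp\Big(\sum_{j\le k}\frac{w_j^I}j\Big).$$
The probability is at least $\frac12$ by Markov's inequality, so $Z_k\asymp1+s^2k$. It follows that $z_k\le Z_{k-1}/k\le C(s^2+1/k)$. Splitting the next sum at $j=k/2$, we obtain
$$0\le Z_{k-1}-kz_k=\sum_{j=1}^k(1-w_j^I)z_{k-j}\le C\min(k,s^{-2})\Big(s^2+\frac1k\Big)+Ce^{-cs^2k}Z_k\le C.$$
Therefore
$$\frac{Z_k}{k+1}-\frac{Z_{k-1}}k=\frac{kz_k-Z_{k-1}}{k(k+1)}=O(k^{-2}).$$
So $Z_{k-1}/k$ converges to a limit $z_\infty\asymp s^2$ with error $O(1/k)$, and the same holds for $z_k$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:comp}}

\begin{proof}[Proof of Theorem \ref{thm:comp}]
A uniform permutation has on average one invariant set of each size, and $1/j$ cycles of length $j$. By Lemma \ref{lem:beta} and \eqref{eq:wtail},
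$$\PP(\cA^c)\le2\sum_{j\ge1}e^{-\alpha(s)j},\qquad\PP(\cB^c)\le\sum_{j\ge1}\frac{1-w_j}j.$$
Both probabilities are at most $Cse^{-s/2}$ for $s\ge1$, which proves \eqref{eq:large}. This gives (1) and (2) when $s\to\infty$. By passing to subsequences, we may now assume that $s\le s_0$.

\smallskip\noindent\emph{Proof of (1).} Take $\delta=(s^2N)^{-1/7}$. For a set $J\subset I$,
$$\E\big[\#\{\text{cycles of length $j$ with slope in }J\}\,\one_{\cB(I)}\big]=\frac1j\,\PP(\bar\Gamma_j\in J)\,z^I_{N-j}.$$
We apply this twice, together with \eqref{eq:gamma}. By Lemma \ref{lem:z}, we have $z_{N-j}\le Cs^2$ for $j\le N/2$, and $\sum_{j>N/2}z_{N-j}\le Cs^2N$. First,
$$\PP(\cB_+\setminus\cB_-)\le C\delta\sum_{j\le N}\frac s{\sqrt j}\,e^{-cs^2j}z_{N-j}^{I_+}\le C\delta s^2.$$
Second,
$$\E[L\,\one_{\cB_-}]\le2\sum_{j\le N}e^{-c\delta^4s^2j}z^{I_-}_{N-j}\le C\delta^{-4}.$$
By Lemma \ref{lem:sandwich} and Markov's inequality, $\PP(\cB_-\setminus\cA)\le C\delta^{-6}/N=C\delta s^2$.

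Since $\cA$ is independent of $Y$, Lemma \ref{lem:sandwich} and Chebyshev's inequality give
$$\PP(\cA\setminus\cB_+)\le\frac C{\delta^2s^2N}\,\PP(\cA)\le C\delta\,\PP(\cA).$$
For large $N$, this implies $\PP(\cA)\le2\PP(\cB_+)\le Cs^2$. Adding the three bounds, and using Lemma \ref{lem:z} once more, we get
\begin{equation}\label{eq:AB}
\PP(\cA\triangle\cB)\le C\delta s^2,\qquad\PP(\cB)\ge cs^2.
\end{equation}
Now \eqref{eq:symdiff} proves (1).

\smallskip\noindent\emph{Proof of (2).} By (1), we may work under $\QQ_{N,s}$. Take $I=[b,a]$. The cycle containing the first card has length $j$ with probability $w_jz_{N-j}/(Nz_N)$. By \eqref{eq:gamma} and Lemma \ref{lem:z}, this is $(1+o(1))/N$, uniformly for $j/N$ in compact subsets of $(0,1)$. Given this cycle, the remaining cards have law $\QQ_{N-j,s}$. Iterating, the size-biased cycle lengths converge to uniform stick-breaking, whose decreasing rearrangement is $\mathrm{PD}(1)$.

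\smallskip\noindent\emph{Proof of (3).} Let $c_j$ be the number of cycles of length $j$. The density of $\QQ_{N,s}$ with respect to $U_{\Sym_N}$ is $R_N/\E R_N$, where $R_N=\prod_jw_j^{c_j}\in[0,1]$. Under the uniform measure, the $c_j$ converge to independent variables $\Pi_j\sim\Pois(1/j)$. The factors with $j>J$ change $R_N$ by at most $\sum_{j>J}(1-w_j)/j$ in $L^1$. By \eqref{eq:wtail}, $R_N$ therefore converges in distribution to $R=\prod_jw_j(s_\infty)^{\Pi_j}$. The distance thus tends to $\frac12\E|R/\E R-1|$. Finally, $R/\E R$ is the density of the first Poisson product with respect to the second.
\end{proof}

\section{From the volume formula to the critical window}\label{sec:crit}

Theorem \ref{thm:crit} rests on the following limit for a single component.

\begin{thm}\label{thm:critcomp}
Let $N\to\infty$ and $s^2N\to\kappa\in(0,\infty)$. The density in Definition \ref{def:S} has finite total mass. Under $\TT_{N,s}$, the cycle lengths, listed in uniformly random order and divided by $N$, converge in distribution to $\mathsf S_\kappa$.
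\end{thm}

\begin{proof}
For a uniform permutation, the randomly ordered cycle lengths equal $\mu=(\mu_1,\ldots,\mu_\ell)$ with probability $1/(\ell!\,\mu_1\cdots\mu_\ell)$. Put $x_i=\mu_i/N$. By Theorem \ref{thm:exact}, the probability of $\mu$ under $\TT_{N,s}$ is proportional to
\begin{equation}\label{eq:riemann}
\frac{W(\mu)}{\ell!\,x_1\cdots x_\ell}\,N^{-(\ell-1)}.
\end{equation}
Fix $\ell$, and let $x$ converge to a point with positive entries. By the central limit theorem, $\sqrt N(D_i-x_i)_{i\le\ell}$ converges to $(\zeta_i)_{i\le\ell}$. Also, $\sqrt N(\psi_s(u)-u)\to\frac{\sqrt\kappa}2u(1-u)$ uniformly in $u$. For each nonempty proper set $A$, the variable $\zeta(A)$ has a density. Hence $W(\mu)\to\Phi_\kappa(x)$, and \eqref{eq:riemann} is a Riemann sum for the density of Definition \ref{def:S}.

It remains to control large $\ell$ and small $x_i$. The event $\{|Y/N-1|\le2N^{-1/2}\}$ has probability at least $\frac34$ and is independent of $\cA$ given $\sigma$. On the intersection of these two events, \eqref{eq:slopes} puts all slopes within $CN^{-1/2}$ of $1$. By \eqref{eq:density},
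$$W(\mu)\le\frac43\prod_{i=1}^\ell\big(C\sqrt{x_i}\big),$$
where $C$ depends on $\kappa$. Some $x_i$ is at least $1/\ell$, and $N^{-1}\sum_{j\le uN}(j/N)^{-1/2}\le2\sqrt u$. So the sum of \eqref{eq:riemann} over all $\mu$ with $\ell$ parts is at most $C^\ell/\ell!$. For $u<1/\ell$, the sum over those with $\min_ix_i\le u$ is at most $\sqrt u\,C^\ell/\ell!$. The measures \eqref{eq:riemann} therefore converge weakly, together with their total masses, to a finite measure. This measure is nonzero because $\ell=1$ contributes mass $1$. Normalizing gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:crit}]
By Aldous \cite[Corollary 2 and Proposition 4]{Al}, the ordered component sizes $N_1\ge N_2\ge\cdots$, divided by $n^{2/3}$, converge in distribution in $\ell^2$ to $(\gamma_i)$. We may assume that the convergence is almost sure. For the $i$-th component, $s^2N_i=t^2N_i^3/n^2\to\gamma_i^3>0$. By Theorem \ref{thm:critcomp} and conditional independence, the cycles in any fixed number $J$ of the largest components converge jointly to the stated limit. The squared rescaled lengths of all other cycles sum to at most $n^{-4/3}\sum_{i>J}N_i^2$. This tends to $0$ as $n\to\infty$ and then $J\to\infty$.
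\end{proof}

\section{From continuous time to a fixed number of shuffles}\label{sec:fixed}

We now prove Theorem \ref{thm:discrete} in the following form.

\begin{thm}\label{thm:fixed}
Fix $\varepsilon,\Lambda>0$. Let $N\to\infty$ and $K\ge(1+\varepsilon)N$, and define $s$ by $\frac s2\coth\frac s2=K/(N-1)$. Call $\sigma\in\Sym_N$ \emph{typical} if it has sign $(-1)^K$ and $\sum_i\mu_i^{-1/2}\le\Lambda$. Then the following hold.
\begin{enumerate}
\item Formula \eqref{eq:hurwitz} holds uniformly over typical $\sigma$.
\item The probability measure proportional to $H_K$ is within $o(1)$, in total variation, of $\QQ_{N,s}$ conditioned on the sign $(-1)^K$.
\end{enumerate}
\end{thm}

The assertion of Theorem \ref{thm:discrete} about $P_n^{*k}$ follows. Given the components, and given the number $K$ of transpositions inside the largest one, these transpositions form a uniform $K$-tuple with connected graph. When $k\ge(\frac12+\varepsilon)n$, the giant component has $N\ge cn$ vertices and at least $(1+c)N$ edges with high probability, where $c$ depends on $\varepsilon$.

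Throughout the proof, $s$ is bounded away from $0$. By passing to subsequences, we may assume that either $s\to\infty$ or $s\to s_\infty\in(0,\infty)$. We put $\beta=s/N$ and $m=K-N+1$.

\subsection{A formula for fixed $K$}

For $\xi\in[0,N]^{N-1}$, with order statistics $\xi_{(1)}\le\cdots\le\xi_{(N-1)}$, define
$$\chi_\sigma(\xi):=\sum_{A_1\subsetneq\cdots\subsetneq A_r}(-1)^r\prod_{i=1}^r\one\{\xi_{(|A_i|)}>|A_i|\},\qquad S(\xi):=\sum_{i=1}^{N-1}\Big(\frac N2-\xi_i\Big),$$
where the first sum runs over the chains of $\sigma$. Neither function depends on $\beta$.

Let $\xi_1,\ldots,\xi_{N-1}$ be independent, with density proportional to $e^{-\beta\xi}$ on $[0,N]$. The variables $\psi_s(\xi_i/N)$ are uniform on $[0,1]$. Their order statistics are therefore distributed as the partial sums $y([j])/Y$. Taking expectations in Lemma \ref{lem:chains}, applied to $F(N)y/Y$, gives
\begin{equation}\label{eq:Wchi}
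W(\sigma)=\E\,\chi_\sigma(\xi).
\end{equation}
Moreover, Lemma \ref{lem:beta} gives
\begin{equation}\label{eq:xitail}
\PP(\xi_{(j)}>j)\le e^{-\alpha(s)\min(j,N-j)}.
\end{equation}
Set
$$T=\beta S(\xi),\qquad\rho=(T/m)_+^m\,e^{m-T}\in[0,1],\qquad R=\frac{2\,K!}{N!\,m!}\int_{[0,N]^{N-1}}S_+^m\,d\xi.$$

\begin{lemma}\label{lem:fixedK}
Let $\mathcal P=\{\xi_{(j)}\le j\text{ for all }j\}$. Then, for every $\sigma$ of sign $(-1)^K$,
$$H_K(\sigma)=R\,\frac{\E[\rho\chi_\sigma]}{\E\rho},\qquad\sum_{\sigma'\in\Sym_N}H_K(\sigma')=\frac{N!}2\,R\,\frac{\E[\rho\one_{\mathcal P}]}{\E\rho},\qquad\PP(\mathcal P)=\PP(\cA).$$
Moreover, $\E\rho$ is bounded away from $0$, and $R$ is asymptotic to the factor in front of the product in \eqref{eq:hurwitz}.
\end{lemma}

\begin{proof}
By Theorem \ref{thm:exact} and \eqref{eq:Wchi}, for every $\beta>0$ and every $\sigma\in\Sym_N$,
$$e^{\beta\binom N2}g_N(\sigma)=\frac{\beta^{N-1}}{N!}\int e^{\beta S}\chi_\sigma\,d\xi.$$
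Comparing with \eqref{eq:egf}, we get
\begin{equation}\label{eq:moment}
H_{N-1+j}(\sigma)=\frac{(N-1+j)!}{N!\,j!}\int S^j\chi_\sigma\,d\xi\qquad(j\ge0).
\end{equation}
Suppose $\sigma$ has sign $(-1)^K$. The left side vanishes unless $j\equiv m\pmod2$. The image of $\chi_\sigma\,d\xi$ under $S$ is a signed measure with compact support, so it is determined by its moments. It is therefore even if $m$ is even, and odd if $m$ is odd. Hence $\int S^m\chi_\sigma=2\int S_+^m\chi_\sigma$. Since $S_+^m$ is proportional to $\rho\,e^{\beta S}$, the first formula follows.

A uniform permutation has on average exactly one chain with any prescribed list of sizes. So the average of $\chi_\sigma$ over $\Sym_N$ is
$$\prod_{j=1}^{N-1}\big(1-\one\{\xi_{(j)}>j\}\big)=\one_{\mathcal P}.$$
On $\mathcal P$ we have $S\ge0$. Summing \eqref{eq:moment} over all permutations gives the second formula, and averaging \eqref{eq:Wchi} gives the third.

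Each $\beta\xi_i$ is a standard exponential variable conditioned to be at most $s$. It has mean $1-b$ and variance $1-ab$. Our choice of $s$ thus gives $\E T=m$, and $\Var T=(N-1)(1-ab)$. When $T-m=O(\sqrt N)$, we have $\log\rho=-(T-m)^2/2m+o(1)$. We conclude that
$$\E\rho=(1+\Var T/m)^{-1/2}+o(1),$$
by the central limit theorem if $s$ is bounded, and by Chebyshev's inequality if $s\to\infty$. This is bounded away from $0$ since $m\ge\varepsilon N$. Finally,
$$R=\frac{2\,K!}{N!}\cdot\frac{m^me^{-m}}{m!}\,\beta^{-K}\Big(2\sinh\frac s2\Big)^{N-1}\E\rho.$$
The last assertion follows from Stirling's formula and $m+\Var T=K-(N-1)ab$.
\end{proof}

\subsection{Removing the weight $\rho$}

\begin{lemma}\label{lem:local}
Uniformly over typical $\sigma$,
$$\frac{\E[\rho\chi_\sigma]}{\E\rho}=\prod_iw_{\mu_i}+o(1),\qquad\frac{\E[\rho\one_{\mathcal P}]}{\E\rho}=\PP(\cB)+o(1).$$
Both main terms are bounded away from $0$.
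\end{lemma}

\begin{proof}
By \eqref{eq:wtail}, $\sum_i(1-w_{\mu_i})\le C\Lambda$ for typical $\sigma$, and this sum is $o(1)$ if $s\to\infty$. The weights $w_j$ are bounded away from $0$. So $\prod_iw_{\mu_i}$ is bounded away from $0$ for typical $\sigma$. The same holds for $\PP(\cB)$, by the proof of Theorem \ref{thm:comp}.

Define the \emph{depth} of a nonempty chain as $\max_i\min(|A_i|,N-|A_i|)$. In a chain of depth $j$, each set or its complement is a union of cycles of length at most $j$. A typical $\sigma$ has at most $\Lambda\sqrt j$ such cycles. Hence it has at most $(\Lambda\sqrt j+1)^{2\Lambda\sqrt j}$ chains of depth $j$. Let $\chi_\sigma^J$ be the part of $\chi_\sigma$ coming from the empty chain and the chains of depth at most $J$. By \eqref{eq:xitail},
\begin{equation}\label{eq:trunc}
\E|\chi_\sigma-\chi_\sigma^J|\le\sum_{j>J}(\Lambda\sqrt j+1)^{2\Lambda\sqrt j}e^{-\alpha(s)j}.
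\end{equation}
If $s\to\infty$, we take $J=0$ and obtain $\E|\chi_\sigma-1|\to0$. In this case $\PP(\mathcal P)$, $\PP(\cB)$ and $\prod_iw_{\mu_i}$ all tend to $1$, and the lemma follows.

Suppose now that $s\to s_\infty<\infty$, and fix $J$. Let $\mathcal F_J$ be generated by the indices and values of those $\xi_i$ that lie in $[0,J]\cup[N-J,N]$. The variable $\chi_\sigma^J$ is $\mathcal F_J$-measurable, and it is bounded in terms of $J$ and $\Lambda$. The number of these $\xi_i$ has bounded expectation. Given $\mathcal F_J$, the other variables $\beta\xi_i$ are independent and identically distributed, and their mean and variance have changed by $O(J/N)$. So $(T-m)/\sqrt N$ satisfies the same central limit theorem conditionally on $\mathcal F_J$. It follows that $\E[\rho\mid\mathcal F_J]-\E\rho\to0$ in probability, and therefore
$$\E[\rho\chi_\sigma^J]/\E\rho=\E\chi_\sigma^J+o(1).$$
Letting $J\to\infty$, and using \eqref{eq:trunc} and \eqref{eq:Wchi}, we get $\E[\rho\chi_\sigma]/\E\rho=W(\sigma)+o(1)$.

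The same argument applies to $\one_{\mathcal P}$, where we keep only the constraints with $\min(j,N-j)\le J$. It gives $\E[\rho\one_{\mathcal P}]/\E\rho=\PP(\cA)+o(1)$, and this is $\PP(\cB)+o(1)$ by \eqref{eq:AB}.

It remains to compare $W(\sigma)$ with $\prod_iw_{\mu_i}$. Fix a small $\delta$. Lemma \ref{lem:sandwich}, \eqref{eq:gamma}, and the inequalities of Chebyshev and Markov give, for typical $\sigma$,
\begin{align*}
\PP(\cA\triangle\cB\mid\sigma)&\le\frac C{\delta^2N}+C\delta\sum_i\sqrt{\mu_i}\,e^{-c\mu_i}+\frac2{\delta^2N}\sum_i\mu_ie^{-c\delta^4\mu_i}\\
&\le\frac C{\delta^2N}+C\delta\Lambda+\frac{C\Lambda}{\delta^8N}.
\end{align*}
We let $N\to\infty$ and then $\delta\to0$.
\end{proof}

\subsection{Proofs of Theorem \ref{thm:fixed} and Corollary \ref{cor:JS}}

\begin{proof}[Proof of Theorem \ref{thm:fixed}]
Part (1) follows from Lemmas \ref{lem:fixedK} and \ref{lem:local}. These lemmas also show that, on typical permutations,
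$$\frac{H_K(\sigma)}{\sum_{\sigma'}H_K(\sigma')}=(1+o(1))\,\frac{2\prod_iw_{\mu_i}}{N!\,\PP(\cB)}=(2+o(1))\,\QQ_{N,s}(\sigma).$$
Under the uniform measure, the expectation of $\operatorname{sgn}(\sigma)\prod_iw_{\mu_i}$ is the coefficient of $u^N$ in
$$\exp\sum_j\frac{(-1)^{j-1}w_ju^j}j=(1+u)\exp\sum_j\frac{(1-w_j)(-u)^j}j.$$
By \eqref{eq:wtail}, this function is uniformly bounded on a fixed disc of radius greater than $1$. So the coefficient tends to $0$, and each sign has probability $\frac12+o(1)$ under $\QQ_{N,s}$. The two measures in (2) thus have ratio $1+o(1)$ on typical permutations.

Under the uniform measure, $\E\sum_i\mu_i^{-1/2}\le\sum_jj^{-3/2}$. Since $\QQ_{N,s}$ has bounded density, the conditioned measure gives mass at least $1-C/\Lambda$ to typical permutations, with $C$ independent of $\Lambda$. The distance in (2) is therefore at most $C/\Lambda+o(1)$. As $\Lambda$ is arbitrary, (2) follows.
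\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:JS}]
Since $k/n\to\infty$, the stated condition is equivalent to $ke^{-4k/n}\to0$. Let $\tau_1,\tau_2,\ldots$ be independent uniform transpositions. Then $P_n^{*k}$ is the law of the product of the first $k_1$ of them, where $k_1$ is an independent binomial variable with parameters $k$ and $1-1/n$. The parity of $k_1$ is asymptotically uniform, because $(1-2/n)^k\to0$. By Theorem \ref{thm:fixed} and \eqref{eq:large}, given the components and the numbers of transpositions in them, the shuffle on the giant component is asymptotically uniform on a sign class.

Suppose first that $ke^{-4k/n}\to0$. With high probability, the graph then consists of the giant component and a set $\mathcal I$ of isolated vertices. By symmetry, $\mathcal I$ is uniform given its size. It therefore suffices to show that $|\mathcal I|$ is close in total variation to $\Pois(ne^{-2k/n})$ and asymptotically independent of the parity of $k_1$. If $k\ge n\log n$, both sizes are zero with high probability, so we assume $k<n\log n$.

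For fixed $M$, the expected number of cards that are first touched by some $\tau_i$ with $|i-k|\le M\sqrt k$ is $O(M\sqrt k\,e^{-2k/n})=o(1)$. So, with high probability, $\mathcal I$ equals the untouched set after exactly $k$ transpositions, and that set is independent of $k_1$. For the same reason, $\mathcal I$ can be coupled to agree with high probability with the untouched set of $\sigma_t$, where $t=2k/n$.

The size of this last set is a sum of positively related indicators, with mean $\lambda=ne^{-t(n-1)/n}$. By the Stein-Chen bound \cite[Corollary 2.C.4]{BHJ}, its distance to $\Pois(\lambda)$ is at most
$$\lambda^{-1}\big(\Var-\lambda+2\lambda^2/n\big)\le\lambda(e^{t/n}-1)+2\lambda/n=o(1),$$
where $\Var$ denotes its variance. Since $\lambda-ne^{-t}=o(1)$, we conclude that $d_{TV}(P_n^{*k},\nu_n^k)\to0$.

Conversely, suppose that $ke^{-4k/n}\to c\in(0,\infty]$ along a subsequence. The number of components formed by a single transposition then converges to $\Pois(c)$, or to infinity if $c=\infty$. Each of them is a $2$-cycle of the shuffle. Given the components, the giant component contains no $2$-cycle with probability $e^{-1/2}+o(1)$. So the shuffle has no $2$-cycle with probability at most $e^{-c-1/2}+o(1)$. Under $\nu_n^k$, this probability tends to $e^{-1/2}$. Hence the distance does not tend to $0$.
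\end{proof}

\begin{thebibliography}{99}

\bibitem{AP} J.~Abramson and J.~Pitman. Concave majorants of random walks and related Poisson processes. \emph{Combin. Probab. Comput.} 20 (2011).

\bibitem{Al} D.~Aldous. Brownian excursions, critical random graphs and the multiplicative coalescent. \emph{Ann. Probab.} 25 (1997).

\bibitem{AK} G.~Alon and G.~Kozma. The probability of long cycles in interchange processes. \emph{Duke Math. J.} 162 (2013).

\bibitem{BHJ} A.~D. Barbour, L.~Holst and S.~Janson. \emph{Poisson Approximation}. Oxford University Press, 1992.

\bibitem{BD} N.~Berestycki and R.~Durrett. A phase transition in the random transposition random walk. \emph{Probab. Theory Related Fields} 136 (2006).

\bibitem{BK} N.~Berestycki and G.~Kozma. Cycle structure of the interchange process and representation theory. \emph{Bull. Soc. Math. France} 143 (2015).

\bibitem{BSZ} N.~Berestycki, O.~Schramm and O.~Zeitouni. Mixing times for random $k$-cycles and coalescence-fragmentation chains. \emph{Ann. Probab.} 39 (2011).

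\bibitem{BUV} V.~Betz, D.~Ueltschi and Y.~Velenik. Random permutations with cycle weights. \emph{Ann. Appl. Probab.} 21 (2011).

\bibitem{CLW} G.~Chapuy, B.~Louf and H.~Walsh. Random partitions under the Plancherel-Hurwitz measure, high-genus Hurwitz numbers and maps. \emph{Ann. Probab.} 52 (2024).

\bibitem{DS} P.~Diaconis and M.~Shahshahani. Generating a random permutation with random transpositions. \emph{Z. Wahrsch. Verw. Gebiete} 57 (1981).

\bibitem{ELSV} T.~Ekedahl, S.~Lando, M.~Shapiro and A.~Vainshtein. Hurwitz numbers and intersections on moduli spaces of curves. \emph{Invent. Math.} 146 (2001).

\bibitem{HS} R.~van der Hofstad and J.~Spencer. Counting connected graphs asymptotically. \emph{European J. Combin.} 27 (2006).

\bibitem{Hur} A.~Hurwitz. \"Uber Riemann'sche Fl\"achen mit gegebenen Verzweigungspunkten. \emph{Math. Ann.} 39 (1891).

\bibitem{Jac} D.~M. Jackson. Some combinatorial problems associated with products of conjugacy classes of the symmetric group. \emph{J. Combin. Theory Ser. A} 49 (1988).

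\bibitem{JS} V.~Jain and M.~Sawhney. Hitting time mixing for the random transposition walk. arXiv:2410.23944.

\bibitem{JLR} S.~Janson, T.~{\L}uczak and A.~Ruci\'nski. \emph{Random Graphs}. Wiley, 2000.

\bibitem{Mac} I.~G. Macdonald. \emph{Symmetric Functions and Hall Polynomials}, second edition. Oxford University Press, 1995.

\bibitem{Ok} A.~Okounkov. Toda equations for Hurwitz numbers. \emph{Math. Res. Lett.} 7 (2000).

\bibitem{Po} A.~Postnikov. Permutohedra, associahedra, and beyond. \emph{Int. Math. Res. Not.} (2009).

\bibitem{Sch} O.~Schramm. Compositions of random transpositions. \emph{Israel J. Math.} 147 (2005).

\bibitem{Sh1} J.~Shen. The $k$-cycle shuffling with repeated cards. arXiv:2603.27433.

\bibitem{Sh2} J.~Shen. The cutoff profile for random transpositions on repeated cards in the full range of parameters. arXiv:2604.23890.

\bibitem{Sp} J.~Spencer. Enumerating graphs and Brownian motion. \emph{Comm. Pure Appl. Math.} 50 (1997).

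\bibitem{Spi} F.~Spitzer. A combinatorial lemma and its application to probability theory. \emph{Trans. Amer. Math. Soc.} 82 (1956).

\bibitem{T20} L.~Teyssier. Limit profile for random transpositions. \emph{Ann. Probab.} 48 (2020).

\bibitem{T26} L.~Teyssier. Cutoff profiles for conjugacy invariant random walks on symmetric groups. arXiv:2605.28770.

\end{thebibliography}

\end{document}
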